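\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{hyp}{Hypothesis GRH}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\title{Average analytic rank of Jacobians of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Hasse--Weil conjecture and the generalized Riemann hypothesis, we prove that the Jacobians of smooth plane curves of degree $d$ over $\Q$, ordered by height, have average analytic rank bounded by a constant independent of $d$. We bound the higher moments in the same way, and we verify the Katz--Sarnak prediction for the one-level density in a range of support that does not shrink with $d$.
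\end{abstract}

\maketitle

\section{Introduction}

Ranks in a large family of abelian varieties are expected to be small on average, however large the dimension. For elliptic curves over $\Q$, Brumer \cite{brumer} bounded the average analytic rank by $2.3$ under the generalized Riemann hypothesis. This was lowered to $2$ by Heath-Brown \cite{hb} and to $25/14$ by Young \cite{young}, and Bhargava and Shankar \cite{bs} bounded the average Mordell--Weil rank unconditionally.

Both methods have been extended to higher genus. Bhargava and Gross \cite{bg} bounded the average Mordell--Weil rank by $3/2$ for hyperelliptic curves of any genus with a rational Weierstrass point, and Laga \cite{laga} treated the families attached to simply laced Dynkin diagrams. These results rest on parametrizations of Selmer groups, and none is known for plane curves of large degree. The explicit formula applies more widely (see for instance Michel \cite{michel}), but the bounds it has produced grow with the genus. For hyperelliptic curves of genus $g$ over $\Q$ with a rational Weierstrass point, Jeong and Park \cite{jp} recently obtained the conditional bound $\frac12+\frac32g(2g+1)$ for the average analytic rank.

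In this paper we obtain a bound independent of the genus for the family of all smooth plane curves. Let $\cF_d(H)$ be the set of ternary forms $f$ of degree $d$, with integer coefficients in $[-H,H]$, which define a smooth curve $C_f\subset\PP^2_\Q$. Its genus is $g=(d-1)(d-2)/2$. We write $\langle\cdot\rangle$ and $\Prob$ for the average and the probability over $\cF_d(H)$. Let $L(s,f)$ and $N_f$ be the $L$-function and the conductor of the Jacobian of $C_f$. We work under the following standard conjectures.

\begin{hyp}
For every smooth plane curve $C_f$, the function $N_f^{s/2}(2\pi)^{-gs}\Gamma(s)^gL(s,f)$ extends to an entire function of order $1$, is invariant up to sign under $s\mapsto2-s$, and has all its zeroes on the line $\operatorname{Re}s=1$. The Dedekind zeta functions of number fields satisfy the Riemann hypothesis.
\end{hyp}

The analytic rank $r(f)$ is the order of vanishing of $L(s,f)$ at $s=1$.

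\begin{thm}\label{mainthm}
Assume Hypothesis GRH. For every $d\geq4$,
\[\limsup_{H\to\infty}\,\langle r(f)\rangle\leq432+\tfrac12.\]
Moreover, for every even $k\geq2$ and every $d\geq2k$,
\[\limsup_{H\to\infty}\,\langle r(f)^k\rangle\leq(55k^3)^k.\]
\end{thm}

\begin{cor}\label{cor}
Assume Hypothesis GRH. For $d\geq4$ and $0<t\leq d^3$,
\[\limsup_{H\to\infty}\,\Prob\big(r(f)\geq t\big)\leq4\cdot2^{-(t/110)^{1/3}}.\]
\end{cor}

If the Birch and Swinnerton-Dyer conjecture also holds, these are statements about Mordell--Weil ranks. Chabauty's condition that the rank be less than $g$ then fails for at most a proportion $O(\exp(-cd^{2/3}))$ of plane curves, with $c>0$ absolute.

The first part of Theorem \ref{mainthm} comes from a result on the zeroes $1+i\gamma$ of $L(s,f)$ near the central point. For a real even Schwartz function $\phi$, with Fourier transform $\widehat\phi(u)=\int\phi(x)e^{-2\pi iux}dx$, put
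\[\cL=\langle\log N_f\rangle,\qquad\cD(f,\phi)=\sum_\gamma\phi\left(\frac{\gamma\cL}{2\pi}\right).\]

\begin{thm}\label{density}
Assume Hypothesis GRH. If $d\geq4$ and $\widehat\phi$ is supported in $[-\frac1{432},\frac1{432}]$, then
\[\lim_{H\to\infty}\langle\cD(f,\phi)\rangle=\widehat\phi(0)+\tfrac12\phi(0).\]
\end{thm}

\begin{rem}
This is the limit predicted by Katz and Sarnak \cite{ks} for an orthogonal family. Their philosophy also suggests that the average rank is exactly $1/2$. We do not prove this, and we have not tried to optimize the constants.
\end{rem}

The discriminant of $f$ has size about $H^{3(d-1)^2}$, so a bound independent of $d$ requires the primes up to $H^{cd^2}$ in the explicit formula. But $f$ is equidistributed modulo $p$ only for $p$ up to $H$, and this range gives a bound of order $d^2$. We therefore look at one point $z\in\PP^2(\F_p)$ at a time. A sum-product argument of Glibichuk and Konyagin \cite{gk} shows that $f(z)$ is still equidistributed, unless $z$ lies on the reduction of a curve of small degree and height. Away from these curves we recover the model of independent Bernoulli variables familiar from the work of Poonen \cite{poonen} and of Bucur, David, Feigon and Lal\'in \cite{bdfl} over a fixed finite field. The remaining points are too many to discard. We show that their contribution cancels over $p$, because a typical $C_f$ meets every one of the small irreducible curves in a single Galois orbit. To prove this we detect irreducibility by counting points modulo primes, as Breuillard and Varj\'u \cite{bv} do for random polynomials.

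\subsection{Outline of the article}
Section \ref{basic} fixes the notation and collects facts about conductors and reduction modulo $p$. In Section \ref{explicit} we write the explicit formula as a sum over closed points of $\PP^2_\Z$. Section \ref{values} gives a criterion for the values of $f$ at several closed points to be independent. In Section \ref{small} we prove the irreducibility statement, and in Section \ref{special} we use it to remove the points that lie on small curves. The moments of what is left are computed in Section \ref{moments}, and the results above are deduced in Section \ref{proof}.

\section{Basic facts on plane curves}\label{basic}

We assume Hypothesis GRH throughout. Fix an even $k\geq2$ and $d\geq2k$, and set
\[d_1=\lfloor d/k\rfloor,\qquad e=\left\lfloor\frac{d_1-1}3\right\rfloor,\qquad m=\binom{e+2}2,\qquad M=\binom{d+2}2,\qquad\sigma=\frac1{54k^3}.\]
Thus $d_1\geq\max(2,3e+1)$ and $d<k(3e+4)$. Since $(3e+4)^2\leq18m$, we can fix $0<\epsilon<1$ with
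\begin{equation}\label{epsilon}
3(d-1)^2\sigma<(1-\epsilon)m/k.
\end{equation}
We will use the parameters
\[T=H^{(1-\epsilon)/(3k)},\qquad X=T^{3m},\qquad U=H^{(1-\epsilon/2)/k},\qquad R=\exp\big(\sqrt{\log H}\big).\]
We always take $H$ large. Implied constants may depend on $d$, $k$, $\epsilon$ and on the test functions and weights in use.

Let $V_j$ be the group of forms of degree $j$ in $\Z[x_0,x_1,x_2]$. Let $\|h\|$ be the sum of the absolute values of the coefficients of $h$, so that $\|hh'\|\leq\|h\|\|h'\|$, and put
\[B(j,t)=\{h\in V_j:\|h\|\leq t\}.\]
We write $V(h_1,\dots,h_s)\subset\PP^2_\Z$ for the common zero set of the forms $h_i$, and $\cont(f)$ for the greatest common divisor of the coefficients of $f$.

\subsection{The conductor}
The discriminant $\Delta(f)$ is a geometrically irreducible polynomial of degree $3(d-1)^2$ in the coefficients of $f$, and $f$ defines a smooth curve modulo every prime $p\nmid\Delta(f)$. A general singular plane curve of degree $d$ is irreducible with one node. Call a form over a field \emph{degenerate} unless it defines a geometrically integral curve which is smooth or has a single node as its only singularity. The degenerate forms make up a closed subset of $\mathbb A^M_\Z$ whose generic fiber has codimension at least $2$. Let $\rho(f)$ be the product of the primes modulo which $f$ is degenerate.

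\begin{lem}\label{conductor}
We have $\Prob(\rho(f)>R)\ll R^{-1/3}$. All $f\in\cF_d(H)$ satisfy $\log N_f\ll\log H$, and those with $\rho(f)\leq R$ satisfy
\[\log N_f\leq3(d-1)^2\log H+O\big(\sqrt{\log H}\big).\]
Furthermore,
\begin{equation}\label{sizeL}
\log H\ll\cL\leq\big(3(d-1)^2+o(1)\big)\log H.
\end{equation}
\end{lem}

\begin{proof}
We use Ekedahl's sieve in the form of \cite[Theorem 3.3]{bhargava}. For a fixed subscheme of $\mathbb A^M_\Z$ of codimension at least $2$, the proportion of integer points of $[-H,H]^M$ which reduce into it modulo some prime $p>P$ is $O(1/P+1/H)$. So $\rho(f)$ has a prime factor greater than $\sqrt R$ with probability $O(R^{-1/2})$. If it has none and $\rho(f)>R$, then it has a squarefree divisor $n\in(\sqrt R,R]$. There are $O(p^{M-2})$ degenerate forms modulo $p$, so $\Prob(n\mid\rho(f))\ll n^{-5/3}$. Summing over $n$ proves the first claim.

The exponents in $N_f$ are bounded in terms of $g$ by \cite{bk}, and they vanish for $p\nmid\Delta(f)$. If $p\mid\Delta(f)$ and $p\nmid\rho(f)$, the Jacobian is semistable of toric rank $1$, so the exponent is $1$. This gives all the upper bounds. By the Lang--Weil estimate, the last case occurs with probability $\gg1/p$ for each large prime $p\leq\sqrt H$, whence $\cL\gg\log H$.
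\end{proof}

\subsection{Reduction modulo primes}
For a number field $F$, let $n_F(p)$ be the number of primes of $F$ of norm $p$. If $F$ has degree $O(1)$ and discriminant at most $H^{O(1)}$ in absolute value, the Riemann hypothesis for $\zeta_F$ gives \cite{lo}
\begin{equation}\label{pit}
\sum_{p\leq y}n_F(p)\log p=y+O\big(\sqrt y\log^2H\big)\qquad(2\leq y\leq H^{O(1)}).
\end{equation}

\begin{lem}\label{spread}
Let $h_1,\dots,h_s$ be at most three nonzero forms of degree at most $d$, with $\|h_i\|\ll H$. There is a positive integer $D\leq H^{O(1)}$ with the following properties.
\begin{itemize}
\item[(a)] Suppose that $V=V(h_1,\dots,h_s)$ has finitely many points over $\overline\Q$. Then over $\Z[1/D]$ the reduced scheme $V$ is the disjoint union of the schemes $\Spec\mathcal O_F[1/D]$, where $F$ runs over the residue fields of the points of $V_\Q$. In particular $\#V(\F_p)=\sum_Fn_F(p)$ for $p\nmid D$.
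\item[(b)] Suppose that $s=1$ and $h_1$ is irreducible over $\Q$. Then there is a number field $F$ such that $\#V(h_1)(\F_p)=n_F(p)p+O(\sqrt p)$ for $p\nmid D$.
\end{itemize}
The estimate \eqref{pit} applies to all these fields.
\end{lem}

\begin{proof}
Fix the degrees, and let $S$ be an integral closed subscheme, dominating $\Spec\Z$, of the affine space of coefficients. Consider the universal zero set over $S$ with its reduced structure. If its generic fiber is infinite, so is every fiber. If its generic fiber is finite, then it is finite \'etale over a dense open subset of $S$, as the function field has characteristic $0$. In case (b), the geometric irreducible components of the fibers are likewise parametrized by a finite \'etale scheme over a dense open subset.

By Noetherian induction, all rational points of the coefficient space are covered by finitely many such open subsets, each of the form $\{G\neq0\}\subset S$ for an integer polynomial $G$. Take one that contains $(h_1,\dots,h_s)$, and put $D=|G(h_1,\dots,h_s)|$. Our forms define a $\Z[1/D]$-point of this subset, and pulling back gives (a). In (b) the scheme of components pulls back to $\Spec\mathcal O_F[1/D]$ for a single field $F$. So exactly $n_F(p)$ components are defined over $\F_p$. Each of them has $p+O(\sqrt p)$ rational points, and the others have $O(1)$. Finally, all these fields have bounded degree and are unramified outside $D$, so their discriminants are $O(D^{O(1)})$.
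\end{proof}

We will often use that such an integer $D$ has $O(\log H)$ prime factors, of which only $O(1)$ exceed $T$.

\section{The explicit formula}\label{explicit}

From now on $\widehat\phi$ is supported in $[-\sigma,\sigma]$. Until Section \ref{proof}, the only property of the scaling factor $\cL$ that we use is \eqref{sizeL}. Put
\[b(n)=\frac{\log n}n\,\widehat\phi\left(\frac{\log n}\cL\right).\]
By \eqref{epsilon} and \eqref{sizeL}, we have $b(n)=0$ for $n>X$.

The letter $z$ will denote a closed point of $\PP^2_\Z$ whose residue field $\kappa(z)$ is $\F_p$ or $\F_{p^2}$ for some prime $p$. We write $|z|=\#\kappa(z)$ and
\[\xi_z(f)=\mathbf 1_{f(z)=0}-\frac1{|z|}.\]

\begin{lem}\label{Explicit-Formula}
If $f\in\cF_d(H)$ and $\rho(f)\leq R$, then
\[\cD(f,\phi)=\widehat\phi(0)\frac{\log N_f}\cL+\frac{\phi(0)}2+\frac2\cL\sum_zb(|z|)\xi_z(f)+O\left(\frac{\sqrt{\log H}+\cont(f)^3}{\log H}\right).\]
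For every $f\in\cF_d(H)$ we have $\cD(f,\phi)\ll\log H$.
\end{lem}

\begin{proof}
Write $-L'/L(s,f)=\sum_{p,\nu}a(p^\nu)p^{-\nu s}\log p$, so that $|a(p^\nu)|\leq2gp^{\nu/2}$. The usual explicit formula (\cite{mestre}, \cite[Theorem 5.12]{ik}) reads
\[\cD(f,\phi)=\widehat\phi(0)\frac{\log N_f}\cL-\frac2\cL\sum_p\left(a(p)b(p)+\tfrac12a(p^2)b(p^2)\right)+O\left(\frac1\cL\right),\]
where the error includes the gamma factors and the terms with $\nu\geq3$.

Let $p\nmid\Delta(f)$. Then $\#C_f(\F_{p^\nu})=p^\nu+1-a(p^\nu)$. There are $p^2+p+1$ points with $|z|=p$ and $(p^4-p)/2$ points with $|z|=p^2$. Hence
\[-a(p)=\sum_{|z|=p}\xi_z(f)+\frac1p,\qquad-a(p^2)=2\sum_{|z|=p^2}\xi_z(f)+p+O(\sqrt p).\]
By Mertens' theorem, $\cL^{-1}\sum_pp\,b(p^2)=\phi(0)/2+O(1/\cL)$. This gives the main terms, once we bound the error made in the sum over $p$ by using the same expressions at the bad primes.

If $p\mid\Delta(f)$ and $p\nmid\rho(f)$, this error is $O(p^{-1/2}\log p)$ by the Weil bound, and the total is $O(\sqrt{\log H})$. If $p\mid\rho(f)$ and $p\nmid\cont(f)$, it is $O(\log p)$, and the total is $O(\log R)$. If $p\mid\cont(f)$, it is $O(p^2\log p)$, and the total is $O(\cont(f)^3)$.

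The last claim holds because there are $O(\log N_f+\log(|t|+2))$ zeroes with $|\gamma-t|\leq1$ \cite[Proposition 5.7]{ik}.
\end{proof}

\section{Values of small forms}\label{values}

To evaluate forms at a point of the projective plane, we fix coordinates for the point, one of which equals $1$. Multiplying by the corresponding variable shows that the set of values of $B(j,t)$ increases with $j$.

The next lemma adapts the ratio set argument of \cite{gk}, which goes back to Bourgain, Katz and Tao \cite{bkt}.

\begin{lem}\label{growth}
Consider a point $z$ as above, or a closed point of $\PP^2_\Q$, and let $F$ be its residue field. Let $Y\subset F$ be the set of values of $B(e,T)$ at this point. For each $j\geq1$ there is a constant $C_j\geq1$, depending only on $j$, such that the set $Y_j$ of values of $B(je+1,C_jT^j)$ satisfies
\[\#Y_j\geq2^{1-j}\min\big((\#Y)^j,\#F\big).\]
\end{lem}

\begin{proof}
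Take $C_1=1$. For the inductive step, consider the finite set
\[Q=\left\{\frac{x-x'}{y-y'}:x,x'\in Y_j,\ y,y'\in Y,\ y\neq y'\right\}.\]
It contains $0$, since $0,1\in Y$. Put $n=\#Y_j\cdot\#Y$.

Suppose that $Q=F$. The number of solutions of $x+\lambda y=x'+\lambda y'$ is at most $n+n^2/\#F$ on average over $\lambda\in F$. By the Cauchy--Schwarz inequality, some $\lambda\in Q$ satisfies $\#(Y_j+\lambda Y)\geq\frac12\min(n,\#F)$.

Suppose that $Q\neq F$. Then $Q$ is not stable under addition of all three coordinates of the point. Indeed, these generate the additive group of $F$ when $F$ is $\F_p$ or $\F_{p^2}$, and in characteristic $0$ no nonempty finite set is stable under addition of $1$. So there are a coordinate $u$ and an element $\lambda\in Q+u$ outside $Q$. For this $\lambda$ we have $\#(Y_j+\lambda Y)=n$.

In both cases $\lambda=(x-x')/(y-y')+u$, where $u$ is $0$ or a coordinate. The set
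\[(y-y')(Y_j+\lambda Y)=(y-y')Y_j+\big(x-x'+u(y-y')\big)Y\]
consists of values of $B((j+1)e+1,(4C_j+2)T^{j+1})$. So we may take $C_{j+1}=4C_j+2$.
\end{proof}

We say that $z$ is \emph{free} if every element of $\kappa(z)$ is the value at $z$ of a form in $B(d_1,U)$.

\begin{cor}\label{free}
Fix $\delta>0$. If $H$ is large and $B(e,T)$ takes at least $\delta|z|^{1/3}$ values at $z$, then $z$ is free.
\end{cor}

\begin{proof}
By Lemma \ref{growth}, $\#Y_3\gg_\delta|z|$. The set $Y_3$ is symmetric and contains $0$. It also contains the coordinates of $z$, so it generates $\kappa(z)$ additively. Write an element of $\kappa(z)$ as a shortest sum of elements of $Y_3$. The translates of $Y_3$ by every third partial sum are disjoint, so the sum has $O_\delta(1)$ terms. Thus $B(3e+1,O_\delta(T^3))$ takes all values. Finally, $3e+1\leq d_1$ and $T^3=o(U)$.
\end{proof}

To exploit freeness we need smooth averages. For a smooth compactly supported function $\omega\geq0$ on $V_d\otimes\R=\R^M$ with integral $1$, put
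\[\langle\Phi\rangle_\omega=H^{-M}\sum_{f\in V_d}\omega(f/H)\Phi(f).\]
Since $\#\cF_d(H)\sim(2H)^M$, for every $\delta>0$ there is such an $\omega$ with
\begin{equation}\label{majorant}
\langle\Phi\rangle\leq(1+\delta)\langle\Phi\rangle_\omega\qquad\text{for all }\Phi\geq0\text{ and all large }H.
\end{equation}

\begin{lem}\label{independence}
Let $z_1,\dots,z_j$ be distinct free points, with $0\leq j\leq k$. For every $A>0$,
\[\big\langle\mathbf 1_{f(z_1)=\dots=f(z_j)=0}\big\rangle_\omega=\frac1{|z_1|\cdots|z_j|}+O_A(H^{-A}).\]
\end{lem}

\begin{proof}
Let $z$ be free. For $a\in\kappa(z)$ choose $s(a)\in B(d_1,U)$ with value $a$, taking $s(0)=0$. The kernel of $V_{d_1}\to\kappa(z)$ is generated by the forms $s(a)\pm\mu-s(a\pm\mu(z))$, where $\mu$ is a monomial. To see this, write an element of the kernel as a sum of signed monomials and telescope. These generators have norm at most $2U+1$. The kernel has no common zero other than $z$. Indeed, it contains $pV_{d_1}$, and a point of degree at most $2$ in $\PP^2_{\F_p}$ is cut out by forms of degree $d_1\geq2$.

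Hence for $i\neq l$ there is $h_{il}\in B(d_1,2U+1)$ which vanishes at $z_l$ but not at $z_i$. Let $x$ be a variable not vanishing at $z_i$. The forms in
\[x^{d-jd_1}\prod_{l\neq i}h_{il}\cdot B(d_1,U)\]
take every value at $z_i$ and vanish at the other points. Adding over $i$, we see that $B(d,U')$ maps onto $G=\prod_i\kappa(z_i)$ for some $U'\ll U^k=H^{1-\epsilon/2}$.

A character of $G$ pulls back to a function $f\mapsto e^{2\pi i\theta\cdot f}$ with $\theta\in\R^M$. If the character is non-trivial, then $\theta\cdot h$ is at distance at least $1/3$ from $\Z$ for some $h\in B(d,U')$. So $\theta$ is at distance at least $1/(3U')$ from $\Z^M$. By Poisson summation,
\[\langle e^{2\pi i\theta\cdot f}\rangle_\omega=\sum_{v\in\Z^M}\widehat\omega\big(H(v-\theta)\big)\ll_AH^{-A}.\]
The trivial character gives $1+O_A(H^{-A})$. The lemma follows by averaging over the characters of $G$.
\end{proof}

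\section{Curves of small height}\label{small}

Let $\cW$ be the set of primitive forms $w$, taken up to sign, which are irreducible over $\Q$ and satisfy $1\leq\deg w\leq e$ and $\|w\|\leq T$. By Gelfond's inequality there is a constant $0<c\leq1$ such that
\begin{equation}\label{gelfond}
c\|w\|\leq\|h\|\qquad\text{whenever an integral form $w$ divides $h\in V_e\setminus\{0\}$ in }\Z[x_0,x_1,x_2].
\end{equation}
We say that $f\in\cF_d(H)$ is \emph{good} if
\begin{itemize}
\item[\textbf{(a)}] $\rho(f)\leq R$;
\item[\textbf{(b)}] $V(w,w',f)_\Q$ is empty for all distinct $w,w'\in\cW$;
\item[\textbf{(c)}] $V(w,f)_\Q$ consists of a single closed point for every $w\in\cW$.
\end{itemize}
Under \textbf{(a)}, the form $f$ is geometrically irreducible modulo every $p>R$, and B\'ezout's theorem gives
\begin{equation}\label{bezout}
\#V(w,f)(\overline\F_p)\leq de\qquad(w\in\cW,\ p>R).
\end{equation}

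\begin{thm}\label{mostgood}
The probability that $f$ is not good is $O(R^{-1/3})$.
\end{thm}

This follows from Lemma \ref{conductor} and the next two lemmas. In proving them we may assume $e\geq1$, since otherwise $\cW$ is empty.

\begin{lem}
Property \textbf{(b)} fails with probability $O(T^{-3}\log^6H)$.
\end{lem}

\begin{proof}
Let $\alpha$ run over the closed points of $\PP^2_\Q$ that lie on two distinct curves $w,w'\in\cW$. Let $A_\alpha$ be the number of values of $B(e,T)$ at $\alpha$, so that $T\leq A_\alpha\ll T^m$.

We have $6e+1\leq d$ and $T^6=o(H)$. So by Lemma \ref{growth}, the set $B(d,H)$ takes $\gg A_\alpha^6$ values at $\alpha$. Translating $\{f\in\cF_d(H):f(\alpha)=0\}$ by forms with these values gives disjoint subsets of $[-2H,2H]^M$. Hence
\begin{equation}\label{through}
\Prob(f(\alpha)=0)\ll A_\alpha^{-6}.
\end{equation}

We next count the points $\alpha$ with $A_\alpha\leq A$, where $T\leq A\ll T^m$. Put $P=A\log^2H$, and let $\overline\alpha$ be the closure of such a point in $\PP^2_\Z$. By Lemma \ref{spread}(a) for $V(w,w')$ and by \eqref{pit}, the scheme $\overline\alpha$ has an $\F_p$-point for $\gg A\log H$ primes $p\in(P,2P]$.

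Let $h\in B(e,T)$ with $h(\alpha)\neq0$. Lemma \ref{spread}(a), applied to both $V(w,w')$ and $V(w,w',h)$, shows that $V(h)$ meets $\overline\alpha$ above only $O(1)$ primes $p>P$. The intersection $V(h)\cap\overline\alpha$ depends only on the value $h(\alpha)$, so $O(A)$ primes arise in all. Therefore $\overline\alpha$ contains an $\F_p$-point $z$, with $p\leq2P$, such that a form in $B(e,T)$ vanishes at $z$ exactly when it vanishes at $\alpha$.

Apply this to the forms $x_i^{e-\deg w}w$ with $w\in\cW$. We find that $z$ determines which curves of $\cW$ pass through $\alpha$, and so it determines $\alpha$ up to $e^2$ choices. There are $O(P^3)$ possibilities for $z$. Thus there are $O(A^3\log^6H)$ points with $A_\alpha\leq A$. Summing \eqref{through} over dyadic ranges of $A_\alpha$ completes the proof.
\end{proof}

\begin{lem}
The probability that \textbf{(a)} and \textbf{(b)} hold while \textbf{(c)} fails is $O(T^{-3}\log H)$.
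\end{lem}

\begin{proof}
Fix $w\in\cW$ of degree $j$, and let $A_w$ be the number of classes of $B(e,cT)$ modulo $w$. The monomials not divisible by the leading monomial of $w$ are linearly independent modulo $w$. Hence
\[T^{m_j}\ll A_w\ll T^m,\qquad m_j=\binom{e+2}2-\binom{e-j+2}2\geq\binom{j+2}2-1\geq2.\]
Put $P=A_w^3$. Let $\mathcal G$ be the set of points $z\in V(w)(\F_p)$, with $P<p\leq2P$, such that every form in $B(e,cT)$ vanishing at $z$ is divisible by $w$. The set $B(e,cT)$ is covered by $O(1)$ translates of $B(e,cT/2)$, so the latter has $\gg A_w$ classes modulo $w$. Distinct classes take distinct values at any $z\in\mathcal G$. By Corollary \ref{free}, all points of $\mathcal G$ are free.

Let $S(f)=\#\{z\in\mathcal G:f(z)=0\}$ and $\mu=\sum_{z\in\mathcal G}1/|z|$. Lemma \ref{spread}(b) and \eqref{pit} give $\mu\leq(1+o(1))P/\log P$, and Lemma \ref{independence} gives $\langle(S-\mu)^2\rangle_\omega\leq\mu+O(1)$. By \eqref{majorant} and Chebyshev's inequality,
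\begin{equation}\label{chebyshev}
\Prob\left(S(f)\geq\frac{3P}{2\log P}\right)\ll\frac{\log P}P\ll T^{-3m_j}\log H.
\end{equation}

Now suppose that $f$ satisfies \textbf{(a)} and \textbf{(b)}, and that the nonempty finite scheme $V(w,f)_\Q$ has at least two points. By Lemma \ref{spread}(a) and \eqref{pit},
\[\sum_{P<p\leq2P}\#V(w,f)(\F_p)\geq(2-o(1))\frac P{\log P}.\]
A point counted here which is not in $\mathcal G$ lies on $V(w,h,f)$ for some $h\in B(e,cT)$ not divisible by $w$. This scheme depends only on the class of $h$ modulo $w$. By \eqref{gelfond}, the non-constant irreducible factors of $h$ belong to $\cW\setminus\{w\}$, so $V(w,h,f)_\Q$ is empty by \textbf{(b)}. By Lemma \ref{spread}(a) and \eqref{bezout}, each class therefore accounts for $O(1)$ points. The total is $O(P^{1/3})$, so $f$ belongs to the event in \eqref{chebyshev}.

There are $O(T^{m_j+1})$ forms $w\in\cW$ of degree $j$, and $1-2m_j\leq-3$. Summing \eqref{chebyshev} over $w$ proves the lemma.
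\end{proof}

\section{Special points}\label{special}

Put $\cW(n)=\{w\in\cW:\|w\|^{3m}\leq n\}$, so that
\begin{equation}\label{countW}
\#\cW(n)\ll n^{1/3}.
\end{equation}
A point $z$ with $|z|\leq X$ is \emph{special} if $|z|>R^2$ and $w(z)=0$ for some $w\in\cW(|z|)$. The other points with $|z|\leq X$ are \emph{general}. These notions do not depend on $f$.

\begin{lem}\label{generalfree}
Every general point is free.
\end{lem}

\begin{proof}
Let $z$ be a general point of residue characteristic $p$. If $|z|\leq R^2$, it suffices to note that $B(1,2p)$ takes every value at $z$. Otherwise put $t=|z|^{1/(3m)}$, so that $t\leq T$ and $t<p$. By \eqref{gelfond}, a nonzero form in $B(e,ct)$ is a product of elements of $\cW(|z|)$ and of an integer prime to $p$. So it does not vanish at $z$. The $\gg t^m=|z|^{1/3}$ elements of $B(e,ct/2)$ therefore take distinct values at $z$, and Corollary \ref{free} applies.
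\end{proof}

\begin{prop}\label{specialsum}
If $f$ is good, then
\[\sum_{z\ \mathrm{special}}b(|z|)\xi_z(f)\ll R^{-1/3}\log^2H.\]
\end{prop}

\begin{proof}
First let $|z|=p^2$, so that $p>R$. By \eqref{countW} and \eqref{bezout}, there are $O(p^{8/3})$ such special points, and $f$ vanishes at $O(p^{2/3})$ of them. Their contribution is $\ll\sum_{p>R}p^{-4/3}\log p\ll R^{-1/3}$.

Now let $|z|=p$, with $R^2<p\leq X$. By inclusion-exclusion,
\begin{align*}
\sum_{\substack{z\text{ special}\\|z|=p}}\xi_z(f)={}&\sum_{w\in\cW(p)}\left(\#V(w,f)(\F_p)-\frac{\#V(w)(\F_p)}p\right)\\
&+O\Bigg(\sum_{\substack{w,w'\in\cW(p)\\w\neq w'}}\left(\#V(w,w',f)(\F_p)+\frac{\#V(w,w')(\F_p)}p\right)\Bigg).
\end{align*}
For a fixed pair $w,w'$, the summand in the error term is always $O(1)$. By \textbf{(b)} and Lemma \ref{spread}(a), it is $O(1/p)$ for all but $O(\log H)$ primes. The primes in a range $(P,2P]$ involve $O(P^{2/3})$ pairs, so with the weights $b(p)$ they contribute $O(P^{-1/3}\log^2H)$. Summing over dyadic ranges gives $O(R^{-2/3}\log^2H)$.

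For a fixed $w$, the summand in the main term is also always $O(1)$. By \textbf{(c)} and Lemma \ref{spread}, there are two number fields $F$ and $F'$ such that it equals
\[n_F(p)-n_{F'}(p)+O(p^{-1/2})\]
for all but $O(\log H)$ primes. The main terms in \eqref{pit} for $F$ and $F'$ cancel. The primes at which $w$ occurs form an interval beginning at $P_w=\max(R^2,\|w\|^{3m})$. Partial summation therefore bounds the contribution of $w$ by $O(P_w^{-1/2}\log^2H)$. Finally, \eqref{countW} gives $\sum_wP_w^{-1/2}\ll(R^2)^{1/3-1/2}=R^{-1/3}$.
\end{proof}

\section{Moments}\label{moments}

It remains to study
\[Z(f)=\frac2\cL\sum_{z\text{ general}}b(|z|)\xi_z(f),\]
which is defined for every $f\in V_d$, good or not. Put $v(\phi)=2\int_\R|u|\widehat\phi(u)^2du$.

\begin{prop}\label{gaussian}
For $1\leq j\leq k$, the average $\langle Z^j\rangle_\omega$ tends, as $H\to\infty$, to the $j$th moment of a Gaussian variable of mean $0$ and variance $v(\phi)$.
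\end{prop}

\begin{proof}
Let $\widetilde Z$ be obtained from $Z$ by replacing the indicators $\mathbf 1_{f(z)=0}$ with independent Bernoulli variables of means $1/|z|$. The expansion of $Z^j$ has $H^{O(1)}$ terms with bounded coefficients. Lemmas \ref{generalfree} and \ref{independence} therefore give $\langle Z^j\rangle_\omega=\mathbb E\widetilde Z^j+o(1)$.

The variable $\widetilde Z$ has mean $0$. By \eqref{countW}, there are $p^2+O(p^{4/3})$ general points with $|z|=p\leq X$. The points with $|z|=p^2$ contribute $O(\cL^{-2})$ to the variance in all. Hence
\[\mathbb E\widetilde Z^2=\frac4{\cL^2}\sum_p\frac{\log^2p}p\,\widehat\phi\left(\frac{\log p}\cL\right)^2+o(1)=v(\phi)+o(1).\]
The summands of $\widetilde Z$ are independent and uniformly $O(1/\cL)$. So each cumulant of order at least $3$ is $O(\mathbb E\widetilde Z^2/\cL)$, which tends to $0$.
\end{proof}

Gaussian moments in a restricted range of support were found by Hughes and Rudnick \cite{hr} for Dirichlet $L$-functions. We need only the following consequence.

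\begin{cor}\label{sharp}
We have $\langle Z\rangle\to0$ and $\limsup_{H\to\infty}\langle Z^k\rangle^{1/k}\leq\sqrt{k\,v(\phi)}$.
\end{cor}

\begin{proof}
The second claim follows from \eqref{majorant}, since $(k-1)(k-3)\cdots1\leq k^{k/2}$. For the first, choose $\omega$ supported in $[-2,2]^M$ and within $\delta$ of $2^{-M}\mathbf 1_{[-1,1]^M}$ in $L^2$. By the Cauchy--Schwarz inequality,
\[|\langle Z\rangle-\langle Z\rangle_\omega|\leq(\delta+o(1))\Bigg(H^{-M}\sum_{f\in V_d\cap[-2H,2H]^M}Z(f)^2\Bigg)^{1/2}.\]
The last factor is bounded independently of $\delta$, by Proposition \ref{gaussian} for a fixed weight that is positive on $[-2,2]^M$. Since $\langle Z\rangle_\omega\to0$ and $\delta$ is arbitrary, the claim follows.
\end{proof}

\section{Proof of main theorem}\label{proof}

By Lemma \ref{Explicit-Formula} and Proposition \ref{specialsum}, every good $f$ satisfies
\begin{equation}\label{final}
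\cD(f,\phi)=\widehat\phi(0)\frac{\log N_f}\cL+\frac{\phi(0)}2+Z(f)+O\left(\frac{\cont(f)^3}{\sqrt{\log H}}\right).
\end{equation}
We have $\Prob(\cont(f)=n)\ll n^{-M}$ and $M>3k+1$, so the $k$th moment of the error term tends to $0$. The forms that are not good have probability $O(R^{-1/3})$ by Theorem \ref{mostgood}, and they satisfy $\cD(f,\phi)\ll\log H$. They therefore contribute $o(1)$ to each moment of $\cD(f,\phi)$.

\begin{proof}[Proof of Theorem \ref{density}]
Take $k=2$, so that $\sigma=1/432$, and average \eqref{final} over the good forms. The other forms contribute $o(1)$ to $\langle\log N_f/\cL\rangle=1$ by Lemma \ref{conductor}. They contribute $o(1)$ to $\langle Z\rangle$ by the Cauchy--Schwarz inequality, since $\langle Z^2\rangle\ll1$. The theorem now follows from Corollary \ref{sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\widehat\phi=\psi*\psi$, where $\psi$ is real, even, smooth, of integral $1$ and supported in $[-\sigma/2,\sigma/2]$. Then $\phi\geq0$ and $\phi(0)=1$. As all the $\gamma$ are real, $r(f)\leq\cD(f,\phi)$. When $\psi$ tends to $\sigma^{-1}\mathbf 1_{[-\sigma/2,\sigma/2]}$ in $L^2$, we have
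\[\widehat\phi(0)\to\frac1\sigma=54k^3,\qquad v(\phi)\to4\int_0^1u(1-u)^2du=\frac13.\]
With $k=2$, Theorem \ref{density} gives the first bound.

For the second we use higher moments of the explicit formula, as in \cite{hb}. Replace $\cL$ by $3(d-1)^2\log H$, which also satisfies \eqref{sizeL}. Then \eqref{final} and Corollary \ref{sharp} still hold, and $\log N_f/\cL\leq1+o(1)$ uniformly for good $f$ by Lemma \ref{conductor}. Minkowski's inequality gives
\[\limsup_{H\to\infty}\,\langle r(f)^k\rangle^{1/k}\leq54k^3+\tfrac12+\sqrt{k/3}\leq55k^3.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bound is trivial for $t<880$. Otherwise let $k$ be the largest even integer with $110k^3\leq t$. Then $k\geq2$, and $2k\leq d$ because $t\leq d^3$. By Theorem \ref{mainthm} and Markov's inequality, the upper limit is at most $(55k^3/t)^k\leq2^{-k}$. Since $k>(t/110)^{1/3}-2$, the result follows.
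\end{proof}

\begin{thebibliography}{99}

\bibitem{bhargava} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{bg} M. Bhargava and B. H. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., Mumbai, 2013, 23--91.

\bibitem{bs} M. Bhargava and A. Shankar, \emph{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. \textbf{181} (2015), 191--242.

\bibitem{bkt} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{bv} E. Breuillard and P. P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

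\bibitem{brumer} A. Brumer, \emph{The average rank of elliptic curves I}, Invent. Math. \textbf{109} (1992), 445--472.

\bibitem{bk} A. Brumer and K. Kramer, \emph{The conductor of an abelian variety}, Compositio Math. \textbf{92} (1994), 227--248.

\bibitem{bdfl} A. Bucur, C. David, B. Feigon and M. Lal\'in, \emph{Fluctuations in the number of points on smooth plane curves over finite fields}, J. Number Theory \textbf{130} (2010), 2528--2541.

\bibitem{gk} A. A. Glibichuk and S. V. Konyagin, \emph{Additive properties of product sets in fields of prime order}, in Additive combinatorics, CRM Proc. Lecture Notes \textbf{43}, Amer. Math. Soc., 2007, 279--286.

\bibitem{hb} D. R. Heath-Brown, \emph{The average analytic rank of elliptic curves}, Duke Math. J. \textbf{122} (2004), 591--623.

\bibitem{hr} C. P. Hughes and Z. Rudnick, \emph{Linear statistics of low-lying zeros of $L$-functions}, Q. J. Math. \textbf{54} (2003), 309--333.

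\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{jp} K. Jeong and J. Park, \emph{Local statistics and average rank of genus $g$ hyperelliptic curves with a Weierstrass point}, arXiv:2607.12381.

\bibitem{ks} N. M. Katz and P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. \textbf{36} (1999), 1--26.

\bibitem{laga} J. Laga, \emph{Graded Lie algebras, compactified Jacobians and arithmetic statistics}, preprint, 2022.

\bibitem{lo} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977, 409--464.

\bibitem{mestre} J.-F. Mestre, \emph{Formules explicites et minorations de conducteurs de vari\'et\'es alg\'ebriques}, Compositio Math. \textbf{58} (1986), 209--232.

\bibitem{michel} P. Michel, \emph{Le rang de familles de vari\'et\'es ab\'eliennes}, J. Algebraic Geom. \textbf{6} (1997), 201--234.

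\bibitem{poonen} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

\bibitem{young} M. P. Young, \emph{Low-lying zeros of families of elliptic curves}, J. Amer. Math. Soc. \textbf{19} (2006), 205--250.

\end{thebibliography}

\end{document}
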